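\documentclass[10pt,a4paper]{amsart}

\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Pot}{\mathcal P}
\newcommand{\Ext}{\mathcal E}
\newcommand{\Com}{\mathcal A}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\contract}{\mathbin{\lrcorner}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\rng}{rng}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\divergence}{div}

\begin{document}

\title[Sharp bounds for the Hodge decomposition]
{Sharp universal bounds for the Hodge decomposition\\ on Euclidean space and on convex domains}
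\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the reflection that exchanges the sum and the difference of the exact and the coexact part of a differential form has norm exactly $p^{*}-1$ on $L^{p}$, where $p^{*}=\max\{p,p/(p-1)\}$.
This holds in every dimension $n\geq2$, in every degree $1\leq k\leq n-1$, and on every convex domain, with or without boundary conditions.
On the whole space it is the conjecture of Iwaniec and Martin, whose planar case is Iwaniec's conjecture on the Beurling--Ahlfors transform.
The proof combines a vector-valued obstacle problem with Burkholder's weak-type function.
We deduce that the norm-minimizing potential operator of a bounded convex domain obeys $L^{p}$ bounds that do not depend on the dimension, the degree, or the shape, and we obtain commuting extension operators with corresponding bounds.
Further consequences are the optimal Meyers exponent in all dimensions and the optimal integrability of quasiregular mappings in even dimensions.
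The last section restates the results for vector fields.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A square-integrable differential form splits orthogonally into an exact, a coexact, and a harmonic part.
This splitting is canonical, and so is the associated potential operator, which selects the preimage of least norm under the exterior derivative.
Both are defined by Hilbert space geometry, which says nothing about their size in any other norm.

Nonlinear problems require the de~Rham complex on other scales.
There one usually abandons the canonical objects in favor of averaged Poincar\'e operators.
Licht~\cite{licht} has recently organized these into a decomposition that is \emph{universal}, meaning that one operator serves all function spaces at once, and has built commuting extension operators from it.
The constants in that theory are not controlled, and its potentials minimize no norm.
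This leaves a basic question: how well does the canonical decomposition itself behave on $L^{p}$?
On the whole space, this is a problem of Iwaniec~\cite{iwaniec1982} and of Iwaniec and Martin~\cite{im1993}.
We answer it, with the best constant, on all convex domains.

Let $\Omega\subseteq\R^{n}$ be a convex domain, which may be unbounded or all of $\R^{n}$.
We equip the $L^{2}$ de~Rham complex of $\Omega$ either with no boundary condition or with the homogeneous tangential boundary condition.
Let $P$ and $Q$ be the orthogonal projections onto the closures of the exact and of the coexact forms, and set
\[
    S:=P-Q,\qquad p^{*}:=\max\Big\{p,\frac{p}{p-1}\Big\}.
\]

\begin{theorem}\label{thm:main}
Let $n\geq2$ and let $\Omega\subseteq\R^{n}$ be a convex domain.
For either boundary condition and all $f\in L^{2}(\Omega,\Lambda)$ we have
\begin{gather}
    \|Sf\|_{p}\leq(p^{*}-1)\|f\|_{p},\qquad 1<p<\infty,\label{eq:main}\\
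    \big|\{|Sf|\geq t\}\big|\leq\frac{2}{t}\|f\|_{1},\qquad t>0.\label{eq:main-weak}
\end{gather}
For every $\Omega$, every $p$, and every degree $1\leq k\leq n-1$, the constant $p^{*}-1$ is the smallest for which \eqref{eq:main} holds on $k$-forms.
\end{theorem}

The same method controls the Moore--Penrose inverse $\Pot$ of the exterior derivative.

\begin{theorem}\label{thm:potential}
Let $\Omega\subseteq\R^{n}$ be a bounded convex domain of diameter $\ell$ and let $1\leq k\leq n$.
For either boundary condition and all $f\in L^{2}(\Omega,\Lambda^{k})$ we have
\begin{align}
    \|\Pot f\|_{p}&\leq(p^{*}-1)\sqrt{\frac{p^{*}}{2}}\;\frac{\ell}{\pi}\,\|f\|_{p},&&1<p<\infty,\label{eq:potential}\\
    \|\nabla\Pot f\|_{p}&\leq(p^{*}-1)\|f\|_{p},&&1<p\leq2.\label{eq:potential-gradient}
\end{align}
\end{theorem}

At $p=2$, the constant in \eqref{eq:potential} is that of Payne and Weinberger.
The exact value in Theorem~\ref{thm:main} also determines critical exponents for equations with rough coefficients.

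\begin{theorem}\label{thm:integrability}
Let $U\subseteq\R^{n}$ be open and let $K>1$.
\begin{enumerate}
    \item[(a)]
    Let $1\leq k\leq n-1$, and let $G$ be a measurable field of self-adjoint endomorphisms of $\Lambda^{k}$ with $K^{-1}\leq G\leq K$.
    If $\alpha\in L^{2}_{\loc}(U,\Lambda^{k})$ satisfies $d\alpha=0$ and $d^{*}(G\alpha)=0$, then $\alpha\in L^{p}_{\loc}$ for all $p<2K/(K-1)$.
    \item[(b)]
    Let $n$ be even, and let $F\in W^{1,n}_{\loc}(U,\R^{n})$ satisfy $\|\nabla F\|_{\mathrm{op}}^{n}\leq K\det\nabla F$ almost everywhere.
    Then $F\in W^{1,q}_{\loc}$ for all $q<nK/(K-1)$.
\end{enumerate}
Both statements fail at the endpoint exponent.
\end{theorem}

We now review the background of these results.

\subsection{The Beurling--Ahlfors operator}

On $\R^{n}$ we have $S=(dd^{*}-d^{*}d)\Delta^{-1}$.
On planar $1$-forms this is, up to a complex conjugation, the Beurling--Ahlfors transform.
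Lehto~\cite{lehto} found the lower bound $p^{*}-1$ for its norm, and Iwaniec~\cite{iwaniec1982} conjectured equality.
Martingale and Bellman function methods gave the upper bound $C(p^{*}-1)$ with $C=4$~\cite{banueloswang}, with $C=2$~\cite{nazarovvolberg}, and with $C=1.575$~\cite{banuelosjanakiraman}.

Iwaniec and Martin~\cite{im1993,imbook} studied $S$ in all dimensions and conjectured that its norm is always $p^{*}-1$.
The estimates in~\cite{im1993,banueloslindeman,psw,hytonen} all grow linearly with $n$.
The best of them is Hyt\"onen's bound $(n/2+1)(p^{*}-1)$.
Iwaniec and Martin also showed how the norm of $S$ governs the regularity of quasiregular mappings in even dimensions, and Theorem~\ref{thm:integrability}(b) follows their route.
Its planar case is Astala's theorem~\cite{astala}.
Theorem~\ref{thm:integrability}(a) with $k=1$ identifies the exponent in Meyers' theorem~\cite{meyers}, which Leonetti and Nesi~\cite{leonettinesi} had determined for $n=2$.

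\subsection{Potential operators and regular decompositions}

Averaged Poincar\'e operators gain one derivative on $L^{p}$ for all $1<p<\infty$~\cite{iwanieclutoborski,costabel}.
The explicit Poincar\'e--Friedrichs constants that they yield on convex domains involve the dimension and the eccentricity~\cite{clv}.
For $p=2$, the canonical potential is known to do better: convexity gives Gaffney's inequality with constant one~\cite{mitrea2001} and a Poincar\'e constant $\ell/\pi$ in all degrees~\cite{guerinisavo,pauly}.
Theorem~\ref{thm:potential} carries this independence of the geometry over to $L^{p}$.

Some hypothesis on the domain is necessary.
On a general bounded Lipschitz domain, $S$ is bounded for $2n/(n+1)\leq p\leq2n/(n-1)$~\cite{mcintoshmonniaux}, but it can be unbounded for $p>3$ when $n\geq3$~\cite{fmm}.
On bounded convex domains, Geng and Shen~\cite{gengshen} proved boundedness of the Helmholtz projection for all $1<p<\infty$, with an unspecified constant.

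\subsection{Construction and application}

The proof has two components.
The first is a substitute for the Calder\'on--Zygmund decomposition.
By solving an obstacle problem we write, up to a regularization,
\[
    f=\Delta w+\mu,\qquad|\mu|\leq1,\qquad|\mu|=1\ \text{ where }w\neq0.
\]
Since $S\Delta$ is a differential operator, $Sf$ coincides with $S\mu$ wherever $w$ vanishes.
We take this idea from Ouyang, Spector, and Stockdale~\cite{oss}.
They used an obstacle problem for the half-Laplacian to prove the weak-type bound $2$ for the vector Riesz transform of scalar functions.
We need a version for vector-valued data and for operators that mix the components through boundary conditions.

The second component is the function
\begin{equation}\label{eq:L}
    L(x,y):=\begin{cases}y^{2}-x^{2},&x+y\leq1,\\1-2x,&x+y\geq1,\end{cases}
    \qquad x,y\geq0,
\end{equation}
from Burkholder's proof of the weak-type inequality for martingales~\cite{burkholder}.
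Baernstein and Montgomery-Smith~\cite{bms}, who took up a question of \v{S}ver\'ak, observed that the inequality $\int L(|f|,|Sf|)\leq0$ in the plane would imply Iwaniec's conjecture by averaging over dilations.
The new step in this manuscript is that the obstacle decomposition yields exactly this inequality, through the pointwise estimate in Lemma~\ref{lem:pointwise}.

No kernel estimate enters the argument.
The geometry is used only through the $L^{1}$ contractivity of the Hodge heat flow, so the proof also applies on manifolds of non-negative curvature.
Inserting $\Pot$ into the extension formula of~\cite{licht} gives commuting extension operators whose norm, for $1<p\leq2$, exceeds that of a scalar extension operator by a factor depending on $p$ alone.

\subsection{Context}

The comparisons above refer to the literature known to us.
The subject has moved quickly since~\cite{oss}, and special cases, in particular the planar one, may have been obtained independently.
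Two natural questions are not settled here.
We locate the norms of $P$ and $Q$ only within the interval $[p^{*}/2-1,\,p^{*}/2]$, and we do not prove Theorem~\ref{thm:integrability}(b) in odd dimensions.

\subsection{Organization of the manuscript}

Section~\ref{sec:hodge} collects the properties of the Hodge Laplacian on convex domains.
Section~\ref{sec:obstacle} develops the obstacle decomposition and the resulting abstract inequality.
Section~\ref{sec:sharp} proves Theorem~\ref{thm:main}.
Section~\ref{sec:potential} treats potential and extension operators, and Section~\ref{sec:rough} treats rough coefficients.
Section~\ref{sec:vector} specializes to vector calculus.

\subsection*{Notation}

We write $\Lambda=\bigoplus_{k}\Lambda^{k}$ for the complexified exterior algebra of $\R^{n}$ with its Euclidean norm, and $|\nabla u|^{2}=\sum_{i}|\partial_{i}u|^{2}$.
The symbol $\langle\cdot,\cdot\rangle$ denotes the real part of a pointwise inner product, and $(\cdot,\cdot)$ denotes its integral.
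Inequalities are void when their right-hand side is infinite.
An operator on $L^{2}$ that satisfies an $L^{p}$ bound is identified with its continuous extension to $L^{p}$.

\section{The Hodge Laplacian on convex domains}\label{sec:hodge}

This section reviews the de~Rham complex as a Hilbert complex and establishes the consequences of convexity that we need.

\subsection{The Hilbert complex}

Let $\Omega\subseteq\R^{n}$ be a domain.
The \emph{maximal} exterior derivative has the domain $\{u\in L^{2}(\Omega,\Lambda):du\in L^{2}\}$.
The \emph{minimal} one is the closure of the exterior derivative on $C^{\infty}_{c}(\Omega,\Lambda)$.
These are the two boundary conditions of the introduction.
We let $d$ be either of them and $d^{*}$ its Hilbert space adjoint.

The following facts hold for every Hilbert complex~\cite{bruninglesch}.
The ranges of $d$ and $d^{*}$ are orthogonal.
The operator $D:=d+d^{*}$ is self-adjoint on $\dom d\cap\dom d^{*}$, and
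\[
    \Delta:=D^{2}=dd^{*}+d^{*}d
\]
is non-negative, self-adjoint, and preserves the degree.
If $\Pi$ is the orthogonal projection onto $\ker\Delta$, then $I=P+Q+\Pi$.
Hence $S$ is a self-adjoint contraction that vanishes on $\ker\Delta$ and satisfies
\begin{equation}\label{eq:S-local}
    S\Delta w=dd^{*}w-d^{*}dw,\qquad w\in\dom\Delta.
\end{equation}
The Hodge star is a pointwise isometry that intertwines the Laplacians of the two boundary conditions.

\begin{lemma}\label{lem:local}
If $w\in\dom D$, then $w\in W^{1,2}_{\loc}$ and $\nabla w=0$ almost everywhere on $\{w=0\}$.
If $w\in\dom\Delta$, then $w\in W^{2,2}_{\loc}$ and also $\nabla^{2}w=0$ almost everywhere on $\{w=0\}$.
\end{lemma}
\begin{proof}
The regularity is interior elliptic regularity.
The gradient of a Sobolev function vanishes almost everywhere on its zero set~\cite[Lemma~7.7]{gt}.
We apply this to the components of $w$ and then to those of $\nabla w$.
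\end{proof}

\subsection{Consequences of convexity}

We use the Gaffney--Friedrichs formula; see~\cite{schwarz,mitrea2001}.
If $\Omega$ is bounded and smooth with outer normal $\nu$, and $d$ is maximal, then $\dom D=\{w\in W^{1,2}(\Omega,\Lambda):\nu\contract w=0\text{ on }\partial\Omega\}$ and
\begin{equation}\label{eq:reilly}
    (Dw,Dv)=(\nabla w,\nabla v)+\int_{\partial\Omega}\langle Ww,v\rangle,\qquad w,v\in\dom D.
\end{equation}
Here $W$ is a self-adjoint endomorphism of the tangential forms whose eigenvalues are sums of principal curvatures.
It is non-negative when $\Omega$ is convex.

\begin{proposition}\label{prop:convex}
Let $\Omega$ be a convex domain. For either boundary condition,
\begin{align}
    \|(I+h\Delta)^{-1}f\|_{1}&\leq\|f\|_{1},&&f\in L^{2}(\Omega,\Lambda),\quad h>0,\label{eq:contractive}\\
    \|\nabla u\|_{2}&\leq\|Du\|_{2},&&u\in\dom D.\label{eq:gaffney}
\end{align}
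\end{proposition}
\begin{proof}
By Hodge duality we may assume that $d$ is maximal.

Suppose first that $\Omega$ is bounded and smooth. Then \eqref{eq:gaffney} follows from \eqref{eq:reilly}.
Let $|f|\leq1$ and $w:=(I+h\Delta)^{-1}f$.
Put $\theta:=(1-|w|^{-1})_{+}$ and $v:=\theta w$.
The form $v$ is a Lipschitz function of $w$ and is pointwise parallel to $w$, so $v\in\dom D$.
We have
\[
    \langle\nabla w,\nabla v\rangle=\theta|\nabla w|^{2}+|w|\,\nabla|w|\cdot\nabla\theta\geq0,
    \qquad
    \langle Ww,v\rangle\geq0.
\]
Thus $(Dw,Dv)\geq0$, and testing the equation with $v$ gives
\[
    \int_{\Omega}\theta|w|(|w|-1)\leq(w-f,v)=-h(Dw,Dv)\leq0.
\]
Hence $|w|\leq1$.
The resolvent is therefore a contraction on $L^{\infty}$, and by self-adjointness on $L^{1}$.

A general convex domain is the increasing union of bounded smooth convex domains $\Omega_{j}$.
Let $f\in L^{2}(\Omega,\Lambda)$, and let $w_{j}$ solve $w_{j}+h\Delta w_{j}=f$ on $\Omega_{j}$.
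The forms
\[
    w_{j},\quad\nabla w_{j},\quad dw_{j},\quad d^{*}w_{j},\quad dd^{*}w_{j},\quad d^{*}dw_{j}
\]
are bounded in $L^{2}(\Omega_{j})$, the last two because they are orthogonal and sum to $\Delta w_{j}$.
We extend each of them by zero and pass to a subsequence along which they converge weakly, with limits $w$, $g$, $\rho$, $\sigma$, $\sigma'$, $\rho'$ in this order.
Testing with compactly supported forms gives $\nabla w=g$, $dw=\rho$, and $d\sigma=\sigma'$.

Any $v\in\dom d$ restricts to a member of the maximal domain on $\Omega_{j}$, so
\[
    (w_{j},dv)=(d^{*}w_{j},v),\qquad(dw_{j},dv)=(d^{*}dw_{j},v).
\]
In the limit we obtain $w,\rho\in\dom d^{*}$ with $d^{*}w=\sigma$ and $d^{*}\rho=\rho'$.
Consequently $w\in\dom\Delta$ and $w+h\Delta w=f$.
Weak lower semicontinuity yields $\|w\|_{1}\leq\|f\|_{1}$ and
\[
    \|w\|_{2}^{2}+h\|\nabla w\|_{2}^{2}\leq\lim_{j}(f,w_{j})=\|w\|_{2}^{2}+h\|Dw\|_{2}^{2}.
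\]
This proves \eqref{eq:gaffney} on $\dom\Delta$, which is a core for $D$.
\end{proof}

\begin{remark}\label{rem:subordination}
The formula $e^{-t\Delta}=\lim_{m}(I+t\Delta/m)^{-m}$ and Fatou's lemma show that $e^{-t\Delta}$ is a contraction on $L^{1}$.
By subordination, $e^{-t|D|}$ is an average of these operators with respect to a probability measure, and $(I+h|D|)^{-1}$ is such an average of the $e^{-t|D|}$.
Hence \eqref{eq:contractive} also holds with $|D|=\Delta^{1/2}$ in place of $\Delta$.
\end{remark}

The next statement is known~\cite{guerinisavo,pauly}; we recall the short proof.

\begin{proposition}\label{prop:gap}
Let $\Omega$ be a convex domain.
If $\Omega$ is unbounded, then $\ker\Delta=0$.
If $\Omega$ has finite diameter $\ell$, then $\ker\Delta$ consists of the constant $0$-forms for maximal $d$ and of the constant $n$-forms for minimal $d$, and $\Delta\geq\pi^{2}/\ell^{2}$ on $(\ker\Delta)^{\perp}$.
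\end{proposition}
\begin{proof}
We may assume that $d$ is maximal.
By \eqref{eq:gaffney}, the members of $\ker\Delta$ are constant.
An unbounded convex domain has infinite volume, and on a bounded one the constant forms of positive degree are exact.
This identifies the kernel.

Let $\Omega$ be bounded and let $u\in\dom d$ be orthogonal to $\ker d$.
Then $d^{*}u=0$, and $u$ has mean zero because constant forms are closed.
The Payne--Weinberger inequality~\cite{pw,bebendorf}, applied to the components, and \eqref{eq:gaffney} give
$\|u\|_{2}\leq(\ell/\pi)\|du\|_{2}$.
By the closed range theorem, the adjoint $d^{*}$ satisfies the same inequality on $(\ker d^{*})^{\perp}$.
Applying the two inequalities to $Qu$ and $Pu$ proves the claim.
\end{proof}

\section{The obstacle decomposition}\label{sec:obstacle}

This section does not refer to differential forms.
Let $X$ be a $\sigma$-finite measure space and let $H,H'$ be finite-dimensional inner product spaces.
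We fix a non-negative self-adjoint operator $A$ on $L^{2}(X,H)$ and a linear map $B:\dom A\to L^{2}(X,H')$.
We call the pair $(A,B)$ \emph{admissible} if it has the following properties:
\begin{itemize}
    \item[(A1)] $\|(I+hA)^{-1}f\|_{1}\leq\|f\|_{1}$ for all $h>0$ and $f\in L^{2}(X,H)$;
    \item[(A2)] $\|Bw\|_{2}\leq\|Aw\|_{2}$ for all $w\in\dom A$;
    \item[(A3)] $Bw=0$ almost everywhere on $\{w=0\}$ for all $w\in\dom A$.
\end{itemize}
By (A2) there is a unique contraction $T:L^{2}(X,H)\to L^{2}(X,H')$ that vanishes on $\ker A$ and satisfies $TA=B$.
We call it the \emph{quotient} of the pair.

\subsection{Existence of the decomposition}

The following construction is the Yosida approximation from the theory of monotone operators; compare~\cite{brezis}.

\begin{lemma}\label{lem:obstacle}
Assume {\rm(A1)}. Let $f\in L^{2}(X,H)$ and $\epsilon>0$.
There exist $w\in\dom A$ and $\mu\in L^{2}(X,H)$ such that
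\begin{equation}\label{eq:obstacle}
    f=(A+\epsilon)w+\mu,\qquad
    |\mu|\leq1,\qquad
    |\mu|=1\ \text{ a.e.\ on }\{w\neq0\},\qquad
    \|\mu\|_{2}^{2}\leq(\mu,f).
\end{equation}
\end{lemma}
\begin{proof}
For $\delta>0$ and $\xi\in H$, define
\[
    \sigma_{\delta}(\xi):=\frac{\xi}{\max\{\delta,|\xi|\}},
    \qquad
    j_{\delta}(\xi):=\min_{a+b=\xi}\Big(|a|+\frac{|b|^{2}}{2\delta}\Big).
\]
The function $j_{\delta}$ is convex with gradient $\sigma_{\delta}$, and the minimum is attained at $b=\delta\sigma_{\delta}(\xi)$.
This $b$ is the projection of $\xi$ onto the ball of radius $\delta$.
In particular, $\xi\mapsto\xi-\delta\sigma_{\delta}(\xi)$ is $1$-Lipschitz.

We first show that
\begin{equation}\label{eq:kato}
    (Aw,\sigma_{\delta}(w))\geq0,\qquad w\in\dom A.
\end{equation}
Write $R:=(I+hA)^{-1}$, $b:=\delta\sigma_{\delta}(w)$, and $a:=w-b$.
Then $a\in L^{1}\cap L^{2}$, since it vanishes outside of $\{|w|>\delta\}$.
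As $R$ is a contraction on both $L^{1}$ and $L^{2}$,
\[
    \int j_{\delta}(Rw)\leq\|Ra\|_{1}+\frac{\|Rb\|_{2}^{2}}{2\delta}\leq\|a\|_{1}+\frac{\|b\|_{2}^{2}}{2\delta}=\int j_{\delta}(w).
\]
Convexity now gives $(w-Rw,\sigma_{\delta}(w))\geq\int j_{\delta}(w)-\int j_{\delta}(Rw)\geq0$.
Since $(w-Rw)/h=RAw\to Aw$ as $h\to0$, we obtain \eqref{eq:kato}.

Next, the map
\[
    w\mapsto\big(I+\delta(A+\epsilon)\big)^{-1}\big(\delta f+w-\delta\sigma_{\delta}(w)\big)
\]
has Lipschitz constant at most $(1+\delta\epsilon)^{-1}$ on $L^{2}$.
Its fixed point $w_{\delta}\in\dom A$ satisfies
\[
    f=(A+\epsilon)w_{\delta}+\mu_{\delta},\qquad\mu_{\delta}:=\sigma_{\delta}(w_{\delta}).
\]
Pairing with $\mu_{\delta}$ and using \eqref{eq:kato} yields $\|\mu_{\delta}\|_{2}^{2}\leq(\mu_{\delta},f)$, and hence $\|\mu_{\delta}\|_{2}\leq\|f\|_{2}$.

It remains to let $\delta\to0$.
Put $z_{\delta}:=w_{\delta}-\delta\mu_{\delta}$.
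Pointwise we have $|\mu_{\delta}|\leq1$ and $\langle\mu_{\delta},z_{\delta}\rangle=|z_{\delta}|$, so that $\langle\mu_{\delta}-\mu_{\delta'},z_{\delta}-z_{\delta'}\rangle\geq0$.
Therefore
\[
    \epsilon\|w_{\delta}-w_{\delta'}\|_{2}^{2}
    \leq-(\mu_{\delta}-\mu_{\delta'},w_{\delta}-w_{\delta'})
    \leq-(\mu_{\delta}-\mu_{\delta'},\delta\mu_{\delta}-\delta'\mu_{\delta'})
    \leq2(\delta+\delta')\|f\|_{2}^{2}.
\]
Along a sequence $\delta\to0$, we thus have $w_{\delta}\to w$ in $L^{2}$ and almost everywhere, and $\mu_{\delta}\to\mu$ weakly in $L^{2}$.
It follows that $w=(A+\epsilon)^{-1}(f-\mu)$.
The inequalities $|\mu|\leq1$ and $\|\mu\|_{2}^{2}\leq(\mu,f)$ are preserved under weak limits.
On $\{w\neq0\}$, the $\mu_{\delta}$ converge almost everywhere to $w/|w|$, so $|\mu|=1$ there.
\end{proof}

\subsection{Burkholder's function}

Let
\[
    \kappa(x):=\max_{0\leq m\leq1}(2mx-m^{2})=\begin{cases}x^{2},&0\leq x\leq1,\\2x-1,&x\geq1.\end{cases}
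\]
The function $L$ in \eqref{eq:L} can be written as
\begin{equation}\label{eq:L-min}
    L(x,y)=\min\{y,(1-x)_{+}\}^{2}-\kappa(x).
\end{equation}
In particular, $L$ is continuous and $-x^{2}\leq L(x,y)\leq y^{2}$.
The two terms in the minimum correspond to the two alternatives in the obstacle problem.

\begin{lemma}\label{lem:pointwise}
Let $\xi,\mu\in H$ with $|\mu|\leq1$, and let $\eta,\eta'\in H'$.
If $\eta=\eta'$ or $|\mu|=1$, then
\[
    L(|\xi|,|\eta|)\leq|\eta'|^{2}+|\mu|^{2}-2\langle\mu,\xi\rangle.
\]
\end{lemma}
\begin{proof}
Write $x=|\xi|$.
If $\eta=\eta'$, then \eqref{eq:L-min} and the definition of $\kappa$ give
\[
    L(x,|\eta|)\leq|\eta'|^{2}-\kappa(x)\leq|\eta'|^{2}+|\mu|^{2}-2|\mu|x.
\]
If $|\mu|=1$, then \eqref{eq:L-min} gives
\[
    L(x,|\eta|)\leq(1-x)_{+}^{2}-\kappa(x)=1-2x=|\mu|^{2}-2|\mu|x.
\]
In both cases we conclude with $\langle\mu,\xi\rangle\leq|\mu|x$.
\end{proof}

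The next lemma is known~\cite{burkholder,bms}. We include the computation for completeness.

\begin{lemma}\label{lem:burkholder}
Let $1<p<2$ and $c:=1/(p-1)$. For all $x,y\geq0$,
\begin{gather}
    \int_{0}^{\infty}t^{p-1}L(x/t,y/t)\,dt=\frac{2}{p(2-p)}\,(y-cx)(x+y)^{p-1},\label{eq:average}\\
    y^{p}-c^{p}x^{p}\leq p^{2-p}\,(y-cx)(x+y)^{p-1}.\label{eq:majorant}
\end{gather}
The integral of the absolute value of the integrand in \eqref{eq:average} is at most $C_{p}(x+y)^{p}$.
\end{lemma}
\begin{proof}
With $s:=x+y>0$, the integral equals
\[
    \int_{0}^{s}t^{p-1}\Big(1-\frac{2x}{t}\Big)dt+\int_{s}^{\infty}t^{p-3}(y^{2}-x^{2})\,dt
    =s^{p-1}\Big(\frac{x+y}{p}-\frac{2x}{p-1}+\frac{y-x}{2-p}\Big).
\]
This simplifies to \eqref{eq:average} and also shows the bound for the absolute value.

For \eqref{eq:majorant} we may assume $x+y=1$.
The right-hand side is then the tangent to $\varphi(y):=y^{p}-c^{p}(1-y)^{p}$ at $y_{0}=1/p$.
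The sign of $\varphi''(y)$ is that of $(y/(1-y))^{p-2}-c^{p}$, which decreases in $y$ and is negative at $y_{0}$.
Hence $\varphi$ is convex on some $[0,y_{1}]$ and concave on $[y_{1},1]$, with $y_{1}<y_{0}$.
It therefore suffices to check \eqref{eq:majorant} at $y=0$, where it reads $p^{2-p}(p-1)^{p-1}\leq1$.
This follows from the weighted inequality of the means, because $(2-p)p+(p-1)^{2}=1$.
\end{proof}

\subsection{The abstract inequality}

\begin{theorem}\label{thm:abstract}
Let $T$ be the quotient of an admissible pair $(A,B)$. For all $f\in L^{2}(X,H)$,
\begin{equation}\label{eq:abstract}
    \int_{X}L(|f|,|Tf|)\leq0.
\end{equation}
Consequently, the set $\{|Tf|\geq t\}$ has measure at most $2\|f\|_{1}/t$, and
\[
    \|Tf\|_{p}\leq\frac{1}{p-1}\|f\|_{p},\qquad1<p\leq2.
\]
If $T^{*}$ is also the quotient of an admissible pair, then $\|Tf\|_{p}\leq(p^{*}-1)\|f\|_{p}$ for all $1<p<\infty$.
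\end{theorem}
\begin{proof}
For $\epsilon>0$, the operator $T_{\epsilon}:=B(A+\epsilon)^{-1}=TA(A+\epsilon)^{-1}$ is a contraction on $L^{2}$.
By the spectral theorem, $T_{\epsilon}f\to Tf$ in $L^{2}$ as $\epsilon\to0$.

Let $w$ and $\mu$ be as in \eqref{eq:obstacle}. Then $T_{\epsilon}f=Bw+T_{\epsilon}\mu$.
At almost every point where $w=0$, property (A3) gives $T_{\epsilon}f=T_{\epsilon}\mu$.
At almost every other point, $|\mu|=1$.
Lemma~\ref{lem:pointwise} thus applies almost everywhere with $\xi=f$, $\eta=T_{\epsilon}f$, and $\eta'=T_{\epsilon}\mu$.
Integration gives
\[
    \int_{X}L(|f|,|T_{\epsilon}f|)
    \leq\|T_{\epsilon}\mu\|_{2}^{2}+\|\mu\|_{2}^{2}-2(\mu,f)
    \leq2\|\mu\|_{2}^{2}-2(\mu,f)\leq0.
\]
The integrands are bounded below by $-|f|^{2}$.
Fatou's lemma along an almost everywhere convergent subsequence proves \eqref{eq:abstract}.

We have $L(x,y)=1-2x$ for $y\geq1$, and $L(x,y)\geq-\kappa(x)\geq-2x$ for all $y$.
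Applying \eqref{eq:abstract} to $f/t$ therefore gives the weak-type estimate.

Let $1<p<2$ and $f\in L^{1}\cap L^{2}$.
Then $Tf$ belongs to weak $L^{1}$ and to $L^{2}$, hence to $L^{p}$.
We apply \eqref{eq:abstract} to $f/t$, multiply by $t^{p-1}$, and integrate over $t>0$.
Lemma~\ref{lem:burkholder} justifies the use of Fubini's theorem and yields
\[
    \|Tf\|_{p}^{p}-c^{p}\|f\|_{p}^{p}\leq p^{2-p}\int_{X}(|Tf|-c|f|)(|f|+|Tf|)^{p-1}\leq0.
\]
The bound extends to $L^{p}\cap L^{2}$ by density.
The case $p=2$ is (A2), and the last assertion follows by duality.
\end{proof}

\section{Sharp bounds for the Hodge decomposition}\label{sec:sharp}

We now apply Theorem~\ref{thm:abstract} to several admissible pairs.

\subsection{The main result}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $A=\Delta$ and $B=dd^{*}-d^{*}d$.
Property (A1) is \eqref{eq:contractive}, property (A2) follows from \eqref{eq:S-local}, and (A3) follows from Lemma~\ref{lem:local}.
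The quotient is $S$, which is self-adjoint.
Theorem~\ref{thm:abstract} gives \eqref{eq:main} and \eqref{eq:main-weak}.

For the lower bound we adapt Lehto's example~\cite{lehto}.
If $\alpha\in C^{\infty}_{c}(\Omega,\Lambda^{k-1})$ and $\beta\in C^{\infty}_{c}(\Omega,\Lambda^{k+1})$, then
\[
    S(d\alpha+d^{*}\beta)=d\alpha-d^{*}\beta
\]
for either boundary condition.
The ratio of the $L^{p}$ norms of these two forms is invariant under translations and dilations.
It is thus enough to find such pairs on $\R^{n}$ with ratio close to $p^{*}-1$.

Let first $n=2$ and $k=1$.
Given a complex function $\phi=a+ib$, take $\alpha=a$ and $\beta=b\,dx_{1}\wedge dx_{2}$. Then
\[
    |d\alpha+d^{*}\beta|=2|\partial_{z}\phi|,\qquad|d\alpha-d^{*}\beta|=2|\partial_{\bar z}\phi|.
\]
Choose $\phi=\chi(z)\,z|z|^{-\theta}$, where $0<\theta<2/p$ and $\chi\in C^{\infty}_{c}$ equals one on the unit disk.
Then $\phi\in W^{1,p}$, and on the unit disk
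\[
    |\partial_{z}\phi|=(1-\theta/2)|z|^{-\theta},\qquad|\partial_{\bar z}\phi|=(\theta/2)|z|^{-\theta}.
\]
As $\theta\to2/p$, the integrals over the disk diverge while the remaining ones stay bounded.
So the ratio tends to $1/(p-1)$, and for $\bar\phi$ it tends to $p-1$.
Mollification makes $\phi$ smooth at an arbitrarily small cost.

For general $n$ and $k$, fix a non-zero $\eta\in C^{\infty}_{c}(\R^{n-2})$.
Multiply the smooth planar forms $\alpha$ and $\beta$ from the right by $\eta(x_{3}/R,\dots,x_{n}/R)\,dx_{3}\wedge\dots\wedge dx_{k+1}$.
The terms with a derivative of $\eta$ carry a factor $1/R$, so the ratio tends to the planar one as $R\to\infty$.
\end{proof}

\begin{corollary}\label{cor:projections}
Let $\Omega$ be a convex domain and $1\leq k\leq n-1$.
The norms of $P$ and $Q$ on $L^{p}(\Omega,\Lambda^{k})$ lie between $p^{*}/2-1$ and $p^{*}/2$.
\end{corollary}
\begin{proof}
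By Proposition~\ref{prop:gap}, we have $2P=I+S$ and $2Q=I-S$ in these degrees.
\end{proof}

\subsection{First-order estimates}

\begin{theorem}\label{thm:dirac}
Let $\Omega$ be a convex domain. For either boundary condition,
\begin{align}
    \|\sgn(D)f\|_{p}&\leq(p^{*}-1)\|f\|_{p},&&f\in L^{2}(\Omega,\Lambda),\quad1<p<\infty,\label{eq:sign}\\
    \|\nabla u\|_{p}&\leq(p^{*}-1)\|Du\|_{p},&&u\in\dom D,\quad1<p\leq2.\label{eq:lp-gaffney}
\end{align}
\end{theorem}
\begin{proof}
The pair $(|D|,D)$ is admissible by Remark~\ref{rem:subordination} and Lemma~\ref{lem:local}.
Its quotient is the self-adjoint operator $\sgn(D)$, which proves \eqref{eq:sign}.

The pair $(\Delta,\nabla D)$ is admissible as well, because \eqref{eq:gaffney} gives $\|\nabla Dw\|_{2}\leq\|\Delta w\|_{2}$.
Its quotient $T$ satisfies $TDu=\nabla u$ for $u\in D(\dom\Delta)$, and also for $u\in\ker D$, where both sides vanish.
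The sum of these two spaces is dense in $\dom D$ for the graph norm.
By \eqref{eq:gaffney}, the identity holds on all of $\dom D$, and \eqref{eq:lp-gaffney} follows.
\end{proof}

\begin{remark}
The restriction $p\leq2$ in \eqref{eq:lp-gaffney} cannot be removed.
For each $p>2$, the solutions of the Poisson problem with smooth data in a convex polygon fail in general to lie in $W^{2,p}$ once an angle is close enough to $\pi$~\cite{grisvard}.
\end{remark}

\subsection{Multipliers and manifolds}

\begin{corollary}\label{cor:multiplier}
Let $q(\xi)$ be a homogeneous quadratic polynomial on $\R^{n}$ with values in the linear maps from $H$ to $H'$, and suppose that $\|q(\xi)\|_{\mathrm{op}}\leq|\xi|^{2}$.
Then the Fourier multiplier with symbol $q(\xi)/|\xi|^{2}$ has norm at most $p^{*}-1$ from $L^{p}(\R^{n},H)$ to $L^{p}(\R^{n},H')$ for all $1<p<\infty$.
In particular,
\begin{equation}\label{eq:d-by-gradient}
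    \|dv\|_{p}\leq(p^{*}-1)\|\nabla v\|_{p},\qquad v\in W^{1,p}(\R^{n},\Lambda).
\end{equation}
\end{corollary}
\begin{proof}
The componentwise Laplacian and the differential operator with symbol $q$ form an admissible pair, and the same holds for $q^{*}$.
For \eqref{eq:d-by-gradient}, use $q(\xi)(g_{1},\dots,g_{n}):=\xi\wedge\sum_{i}\xi_{i}g_{i}$. The corresponding multiplier maps $\nabla v$ to $dv$.
\end{proof}

\begin{corollary}
Let $M$ be a complete Riemannian manifold whose Weitzenb\"ock curvature on $k$-forms is non-negative. For $k=1$, this means non-negative Ricci curvature.
Then \eqref{eq:main} and \eqref{eq:main-weak} hold for $k$-forms on $M$.
\end{corollary}
\begin{proof}
Under this hypothesis, the heat semigroup on $k$-forms is pointwise dominated by the scalar heat semigroup~\cite{hsu,bakry}, which gives (A1).
We identify the form bundle with a trivial one through a measurable orthonormal frame.
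Properties (A2) and (A3) hold for $(\Delta,dd^{*}-d^{*}d)$ as before.
\end{proof}

\section{Universal potential and extension operators}\label{sec:potential}

Throughout this section, $\Omega$ is a bounded convex domain of diameter $\ell$.
Negative powers of $\Delta$ and $D$ are taken to be zero on $\ker\Delta$; they are bounded on $L^{2}$ by Proposition~\ref{prop:gap}.

\subsection{The canonical potential operator}

The Moore--Penrose inverse of $d$ is $\Pot=d^{*}\Delta^{-1}$.
It satisfies $d\Pot=P$ on $L^{2}$ and $\Pot d=Q$ on $\dom d$.
We write $[\,\cdot\,]_{j}$ for the component of degree $j$.

\begin{proof}[Proof of Theorem~\ref{thm:potential}]
Consider a degree in which $\ker\Delta$ is trivial.
There, $e^{-t\Delta}$ has norm at most $e^{-t\pi^{2}/\ell^{2}}$ on $L^{2}$, and it is a contraction on $L^{1}$ and, by duality, on $L^{\infty}$.
By the Riesz--Thorin theorem, its norm on $L^{p}$ is at most $\exp(-2\pi^{2}t/(p^{*}\ell^{2}))$.
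The formula $\Delta^{-1/2}=\pi^{-1/2}\int_{0}^{\infty}t^{-1/2}e^{-t\Delta}\,dt$ then gives
\begin{equation}\label{eq:half}
    \|\Delta^{-1/2}g\|_{p}\leq\sqrt{\frac{p^{*}}{2}}\;\frac{\ell}{\pi}\,\|g\|_{p}
\end{equation}
for forms $g$ of that degree.
For $f$ of degree $k$ we have
\[
    \Pot f=[D^{-1}f]_{k-1}=[\sgn(D)\Delta^{-1/2}f]_{k-1}=\Delta^{-1/2}[\sgn(D)f]_{k-1}.
\]
By Proposition~\ref{prop:gap}, the estimate \eqref{eq:half} is available in at least one of the degrees $k$ and $k-1$.
Together with \eqref{eq:sign}, this proves \eqref{eq:potential}.

Let $T$ be the quotient of $(\Delta,\nabla D)$ from the proof of Theorem~\ref{thm:dirac}.
Since $f=DD^{-1}f+\Pi f$ and $T\Pi=0$, we have $Tf=\nabla D^{-1}f$.
Hence $|\nabla\Pot f|\leq|Tf|$ pointwise, and \eqref{eq:potential-gradient} follows from Theorem~\ref{thm:abstract}.
\end{proof}

Let $W^{p}(d,\Lambda^{k})$ be the closure, in the norm $\|u\|_{p}+\|du\|_{p}$, of $C^{\infty}(\overline\Omega,\Lambda^{k})$ for maximal $d$ and of $C^{\infty}_{c}(\Omega,\Lambda^{k})$ for minimal $d$.
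In the first case this is the space of all $u\in L^{p}$ with $du\in L^{p}$; see~\cite{licht}.

\begin{corollary}\label{cor:homotopy}
Let $1<p<\infty$ and $u\in W^{p}(d,\Lambda^{k})$. Then
\begin{equation}\label{eq:homotopy}
    u=d\Pot u+\Pot du+\Pi u.
\end{equation}
The distance in $L^{p}$ from $u$ to the closed forms in $W^{p}(d,\Lambda^{k})$ is at most $(p^{*}-1)\sqrt{p^{*}/2}\,(\ell/\pi)\|du\|_{p}$.
If $1\leq k\leq n-1$, then also $\|\Pot du\|_{p}\leq(p^{*}/2)\|u\|_{p}$.
\end{corollary}
\begin{proof}
The operators $\Pot$, $\Pi$, and $d\Pot=(I-\Pi+S)/2$ are bounded on $L^{p}$.
So \eqref{eq:homotopy} and the identity $\Pot du=Qu$ extend from smooth forms by density.
The form $u-\Pot du$ is closed, and the estimates follow from \eqref{eq:potential} and Corollary~\ref{cor:projections}.
\end{proof}

\begin{remark}
The form $\Pot du$ depends only on $du$.
The last estimate therefore says that the potential of least $L^{2}$ norm is optimal in every $L^{p}$ up to the factor $p^{*}/2$.
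For $p\leq2$, the identity \eqref{eq:homotopy} is a regular decomposition by \eqref{eq:potential-gradient}.
\end{remark}

\subsection{Commuting extension operators}

Let $d$ be maximal and $1<p\leq2$.
On $\Omega$ and on $\R^{n}$ we use the norm
\[
    \|v\|_{1,p}:=\big\|(\ell^{-2}|v|^{2}+|\nabla v|^{2})^{1/2}\big\|_{p}.
\]
Let $\Ext:W^{1,p}(\Omega)\to W^{1,p}(\R^{n})$ be any bounded linear extension operator.
We apply it componentwise to forms and let $M$ be the resulting operator norm.
By the Kahane--Khintchine inequality, $M$ is at most an absolute multiple of the norm of $\Ext$ on scalar functions.
Following~\cite{licht}, we define
\[
    \Com u:=d\Ext\Pot u+\Ext\Pot du.
\]

\begin{theorem}
Let $1<p\leq2$ and $1\leq k\leq n$.
For all $u\in W^{p}(d,\Lambda^{k})$ we have $(\Com u)|_{\Omega}=u$, $d\Com u=\Com du$ on $\R^{n}$, and
\[
    \|\Com u\|_{L^{p}(\R^{n})}\leq(p^{*}-1)^{2}\sqrt{p^{*}}\;M\,\big(\|u\|_{p}+\ell\|du\|_{p}\big).
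\]
\end{theorem}
\begin{proof}
Since $\Pi u=0$, the extension property is \eqref{eq:homotopy}.
Both $d\Com u$ and $\Com du$ equal $d\Ext\Pot du$.
Theorem~\ref{thm:potential} gives
\[
    \|\Pot f\|_{1,p}\leq(p^{*}-1)\Big(1+\frac{1}{\pi}\sqrt{\frac{p^{*}}{2}}\Big)\|f\|_{p}\leq(p^{*}-1)\sqrt{p^{*}}\,\|f\|_{p}.
\]
Moreover, $\|\Ext v\|_{p}\leq\ell M\|v\|_{1,p}$, and $\|d\Ext v\|_{p}\leq(p^{*}-1)M\|v\|_{1,p}$ by \eqref{eq:d-by-gradient}.
We use the first of these with $v=\Pot du$ and the second with $v=\Pot u$.
\end{proof}

\section{Equations with measurable coefficients}\label{sec:rough}

The passage from the norm of $S$ to critical exponents is the classical Neumann series argument, in the form given to it by Iwaniec and Martin~\cite{im1993}.
Let $1\leq k\leq n-1$ and $K>1$, and let $G$ be as in Theorem~\ref{thm:integrability}(a).

\subsection{Global estimates}

\begin{theorem}\label{thm:global}
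Let $\Omega$ be a convex domain, with either boundary condition, and let $p^{*}<2K/(K-1)$.
Suppose that $f,\alpha\in L^{2}(\Omega,\Lambda^{k})$ satisfy $P\alpha=\alpha$ and $d^{*}(G\alpha-f)=0$. Then
\[
    \|\alpha\|_{p}\leq\frac{p^{*}}{1-\tau(p^{*}-1)}\,\|f\|_{p},\qquad\tau:=\frac{K-1}{K+1}.
\]
\end{theorem}
\begin{proof}
On $k$-forms we have $S=2P-I$ and $S^{2}=I$.
Put
\[
    \beta:=G\alpha-f,\qquad h:=(I+G)\alpha,\qquad N:=(I-G)(I+G)^{-1}.
\]
Then $\|N\|_{\mathrm{op}}\leq\tau$ pointwise, and $P\beta=0$. Hence
\[
    S(h-f)=S(\alpha+\beta)=\alpha-\beta=Nh+f,
    \qquad\text{that is,}\qquad
    h=SNh+(I+S)f.
\]
The hypothesis on $p$ means that $\tau(p^{*}-1)<1$.
By Theorem~\ref{thm:main}, the Neumann series for $(I-SN)^{-1}$ converges on both $L^{2}$ and $L^{p}$.
This bounds $\|h\|_{p}$ as claimed, and $|\alpha|\leq|h|$.
\end{proof}

\subsection{Local estimates and quasiregular mappings}

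\begin{proof}[Proof of Theorem~\ref{thm:integrability}]
(a) Fix $2<p<2K/(K-1)$ and extend $G$ by the identity outside of $U$.
Suppose that $\alpha\in L^{r}_{\loc}$ for some $2\leq r<p$.
On a ball compactly contained in $U$, the averaged Poincar\'e operators~\cite{costabel} and Hodge duality provide $\phi,\psi\in W^{1,r}$ with $\alpha=d\phi$ and $G\alpha=d^{*}\psi$.
For a cutoff function $\chi$ supported in the ball, set
\[
    f:=G\,d(\chi\phi)-d^{*}(\chi\psi)=G(d\chi\wedge\phi)+\nabla\chi\contract\psi.
\]
By the Sobolev embedding, $f\in L^{s}$ with $s:=\min\{p,rn/(n-1)\}$.
Theorem~\ref{thm:global} on $\R^{n}$ gives $d(\chi\phi)\in L^{s}$, and so $\alpha\in L^{s}_{\loc}$.
Starting from $r=2$, we reach $s=p$ in finitely many steps.

(b) Let $n=2k$, $J:=\det\nabla F$, and $e:=dy_{1}\wedge\dots\wedge dy_{k}$.
The forms
\[
    \alpha:=F^{*}e,\qquad\beta:=\star^{-1}F^{*}(\star e)
\]
belong to $L^{2}_{\loc}$.
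Approximating $F$ by smooth maps in $W^{1,n}_{\loc}$ shows that $d\alpha=0$ and $d^{*}\beta=0$.

At a point where $J>0$, let $\Phi$ be the pullback by $\nabla F$ on $\Lambda^{k}$.
The identity $\Phi\eta\wedge\Phi\star\zeta=J\,\eta\wedge\star\zeta$ means that $\star^{-1}\Phi\star=J(\Phi^{T})^{-1}$. Thus
\[
    \beta=G\alpha,\qquad G:=J(\Phi\Phi^{T})^{-1},\qquad\langle\alpha,\beta\rangle=J.
\]
For a set $\mathcal I$ of $k$ indices, let $\sigma_{\mathcal I}$ be the product of the corresponding singular values of $\nabla F$.
The eigenvalues of $G$ are $J/\sigma_{\mathcal I}^{2}=\sigma_{\mathcal I^{c}}^{2}/J$.
Both $\sigma_{\mathcal I}^{2}$ and $\sigma_{\mathcal I^{c}}^{2}$ are at most $\|\nabla F\|_{\mathrm{op}}^{n}\leq KJ$, so $K^{-1}\leq G\leq K$.
Where $J=0$ we have $\nabla F=0$, and we put $G:=I$.
Part (a) now gives $\alpha\in L^{p}_{\loc}$ for $p<2K/(K-1)$.
The claim follows from $\|\nabla F\|_{\mathrm{op}}^{n}\leq KJ\leq K^{2}|\alpha|^{2}$.

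The endpoint in (b) fails for $F(x)=x|x|^{1/K-1}$.
For (a), use polar coordinates $(r,\vartheta)$ in the $(x_{1},x_{2})$-plane, let $e':=dx_{3}\wedge\dots\wedge dx_{k+1}$, and take $\alpha=d(r^{1/K}\cos\vartheta)\wedge e'$.
Let $G$ act as $K$ on $dr\wedge e'$, as $K^{-1}$ on $d\vartheta\wedge e'$, and as the identity on their orthogonal complement.
Then $d^{*}(G\alpha)=0$, and $|\alpha|$ is comparable to $r^{1/K-1}$.
\end{proof}

\section{Examples in vector calculus}\label{sec:vector}

We close by translating the results to vector fields.
Let $\Omega\subseteq\R^{3}$ be a bounded convex domain with diameter $\ell$ and outer normal $\nu$.
Boundary conditions are understood in the weak sense.

\begin{theorem}
Let $1<p<\infty$.
\begin{itemize}
    \item
    Every $\mathbf F\in L^{p}(\Omega)^{3}$ splits as $\mathbf F=\grad\phi+\mathbf w$, with $\divergence\mathbf w=0$ and $\nu\cdot\mathbf w=0$, such that
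    \[
        \|\grad\phi-\mathbf w\|_{p}\leq(p^{*}-1)\|\mathbf F\|_{p},
        \qquad
        \max\{\|\grad\phi\|_{p},\|\mathbf w\|_{p}\}\leq\frac{p^{*}}{2}\|\mathbf F\|_{p}.
    \]
    The first constant is optimal. The same holds if $\nu\cdot\mathbf w=0$ is replaced by $\phi=0$ on $\partial\Omega$.
    \item
    Every divergence-free $\mathbf F\in L^{p}(\Omega)^{3}$ equals $\curl\boldsymbol\Psi$ for a field with $\divergence\boldsymbol\Psi=0$, $\nu\cdot\boldsymbol\Psi=0$, and
    \[
        \|\boldsymbol\Psi\|_{p}\leq(p^{*}-1)\sqrt{\frac{p^{*}}{2}}\;\frac{\ell}{\pi}\,\|\mathbf F\|_{p}.
    \]
    \item
    If $p\leq2$, and $\mathbf u\in H^{1}(\Omega)^{3}$ satisfies $\nu\cdot\mathbf u=0$ or $\nu\times\mathbf u=0$, then
    \[
        \|\nabla\mathbf u\|_{p}\leq\frac{1}{p-1}\,\big\|(|\curl\mathbf u|^{2}+|\divergence\mathbf u|^{2})^{1/2}\big\|_{p}.
    \]
\end{itemize}
\end{theorem}
\begin{proof}
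The first item is Theorem~\ref{thm:main} and Corollary~\ref{cor:projections} for $k=1$; the potential $\phi$ is $\Pot\mathbf F$.
The second is Theorem~\ref{thm:potential} and \eqref{eq:homotopy} for $k=2$.
The third is \eqref{eq:lp-gaffney} for $k=1$.
\end{proof}

Corollary~\ref{cor:multiplier} also covers operators outside of the de~Rham complex. Korn's inequality is an example.

\begin{proposition}
For all $n\geq2$, $1<p<\infty$, and $\mathbf u\in C^{\infty}_{c}(\R^{n})^{n}$ we have, with Frobenius norms,
\[
    \|\nabla\mathbf u-\nabla\mathbf u^{T}\|_{p}\leq(p^{*}-1)\,\|\nabla\mathbf u+\nabla\mathbf u^{T}\|_{p}.
\]
\end{proposition}
\begin{proof}
For symmetric matrices $E$, let $q(\xi)E:=(E\xi)\otimes\xi-\xi\otimes(E\xi)$.
The multiplier $q(\xi)/|\xi|^{2}$ maps the symmetric part of $\nabla\mathbf u$ to its skew part.
For $|\xi|=1$, the quantity $|q(\xi)E|^{2}$ is twice the squared length of the component of $E\xi$ orthogonal to $\xi$, which is at most $|E|^{2}$.
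\end{proof}

\end{document}
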